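\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,xcolor,mdframed}
\usepackage[vlined,ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\definecolor{shade}{gray}{0.93}
\newmdtheoremenv[backgroundcolor=shade,linecolor=shade]{result}{Theorem}

\newcommand{\Black}{\mathsf{Black}}
\newcommand{\BW}{\mathsf{BW}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Play}{\mathsf{Play}}
\newcommand{\Flip}{\mathsf{Flip}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\midp}{mid}

\title{Pebbling Directed Acyclic Graphs\\ within a Polylogarithmic Factor of Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

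\begin{document}
\maketitle

\begin{abstract}
We study the memory needed to evaluate a directed acyclic graph of $n$ jobs when a job may be recomputed any number of times. This quantity, the pebbling number, is PSPACE-complete to compute. The best known approximation ratio was $O(n/\log n)$, which is simply the Hopcroft--Paul--Valiant bound on the pebbling number of every graph of bounded in-degree. Demaine and Liu asked whether any smaller ratio can be achieved. We give a deterministic polynomial time algorithm with ratio $O(\log^6 n)$ for the standard (black) and black-white pebbling numbers, and $O(\log^5 n)$ for the reversible pebbling number. It applies to graphs of any in-degree, and it lists the moves of a pebbling within these bounds with polynomial delay.

The algorithm's constraints resemble the delay and phase constraints that Maiti, Rajaraman, Stalfa, Svitkina, and Vijayaraghavan introduced for scheduling with duplication. We impose such constraints at all scales at once, and use them to replace the exponentially many pebble configurations by polynomially many summaries.
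\end{abstract}

\section{Introduction}

A computation that runs short of memory can discard an intermediate result and compute it again later. Compilers do this when they allocate registers, and systems for training neural networks do it under the name of rematerialization~\cite{KPSVW19}. A reversible computation has to repeat a step even to erase its result~\cite{Ben89}. In each case one would like to know how little memory suffices.

The standard model for this question is the \emph{pebble game}~\cite{PH70,Set75}. Jobs are the vertices of a directed acyclic graph (DAG), and a pebble on a job means that its result is in memory. A job can be pebbled when all of its inputs carry pebbles, and pebbles can be removed at will. A pebbling is thus a one-machine schedule that allows duplication of jobs, and its cost is the largest number of pebbles in use at one time. The black-white game~\cite{CS76} and the reversible game~\cite{Ben89} are the corresponding models of nondeterministic and reversible computation.

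Finding the optimal number of pebbles is PSPACE-complete in all three games~\cite{GLT80,HP10,Cha13}, and little has been known about approximating it. Every DAG with $n$ vertices and bounded in-degree has a standard pebbling with $O(n/\log n)$ pebbles~\cite{HPV77}. This gives a ratio of $O(n/\log n)$ without looking at the input. Demaine and Liu~\cite[Section~5]{DL17} name as the main open question in the area whether these games can be approximated within any factor smaller than $n/\log n$, or are instead hard to approximate within constant or logarithmic factors. We answer the algorithmic question for all three games.

\subsection{Our results and techniques}

Write $\BW\le\Black\le\Rev$ for the optimal numbers of pebbles in the black-white, standard, and reversible games. A pebbling that uses nearly optimal space may need superpolynomially many moves~\cite{CS82}, so it cannot in general be printed in polynomial time. We therefore compute a space bound in polynomial time, and list the moves with \emph{polynomial delay}, meaning polynomial time before each move.

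\paragraph{Approximation algorithm for space.}
The algorithm produces a pebbling of the most restricted kind.

\begin{result}[Space approximation]
There is a deterministic polynomial time algorithm that, given a DAG with $n$ vertices and a target vertex, computes a number $R$ with
\[ \Rev\le R\le O(\log^5 n)\cdot\Rev . \]
The moves of a reversible pebbling with at most $R$ pebbles can be listed with polynomial delay.
\end{result}

Our relaxation resembles the linear program of Maiti et al.~\cite{MRSSV20} for scheduling with duplication and communication delay. That program never describes the individual copies of a job. It requires each predecessor to be either separated from the job or charged to a same-phase variable, and it limits the total charge. It also keeps a separate budget for each member of a nested family, because one averaged budget is too weak. Our programs have both features. Here separation means a vertex cut, and the nested family consists of intervals of a topological order. Each of our programs decides one step of a dynamic program with polynomially many states.

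\paragraph{Black and black-white pebbling.}
The same output is nearly optimal against pebblings that may erase and guess.

\begin{result}[Black and black-white pebbling]
The number $R$ of Theorem~1 satisfies $R\le O(\log^6 n)\cdot\BW$. Hence the algorithm is an $O(\log^6 n)$-approximation for both $\Black$ and $\BW$.
\end{result}

\subsection{Related work}

\paragraph{Complexity of pebbling.}
Chan, Lauria, Nordstr\"om, and Vinyals~\cite{CLNV15} proved that approximating $\Black$ or $\Rev$ within any additive constant is PSPACE-hard. For $\Black$, Demaine and Liu~\cite{DL17} raised the additive error to $n^{1/3-\varepsilon}$. The bound of~\cite{HPV77} is tight in the worst case~\cite{PTC77}. Exact algorithms are known for trees (see~\cite{KSS18}), and the memory can be bounded in terms of treewidth~\cite{KPSVW19}. When recomputation is forbidden, the problem is register sufficiency, which has a polylogarithmic approximation based on balanced separators~\cite{KARR90}. That guarantee is relative to the optimum without recomputation, which can be far larger than $\Black$.

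\paragraph{Sources of the techniques.}
Bands and same-phase budgets appear in~\cite{MRSSV20}. We use the two-player game of Dymond and Tompa~\cite{DT85}, which Chan~\cite{Cha13} proved equivalent to reversible pebbling. Vertices that have few marked vertices near them at every scale appear in the work of Erd\H{o}s, Graham, and Szemer\'edi~\cite{EGS75}, and a related count appears in Klawe's pebbling lower bound~\cite{Kla85}. Charging a step to the smallest dyadic interval that contains it is familiar from Valiant's depth reduction~\cite{Val77}. Section~\ref{sec:bw} uses, as a tool, a directed counterpart of the bound on treedepth in terms of pathwidth and longest path due to Hatzel et al.~\cite{HJMPUW24}.

\section{Problem formulation and notation}
\label{sec:prelim}

An instance is a DAG $G=(V,E)$ with $n\ge2$ vertices and a target $t\in V$. We write $N(v)$ for the set of in-neighbors of $v$, and call $v$ \emph{ready} if every vertex of $N(v)$ carries a pebble. A pebbling starts with no pebbles. Each move places or removes one pebble, and a vertex holds at most one.
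\begin{itemize}
\item In a \emph{black} pebbling, a pebble may be placed on a ready vertex and removed at any time. The target must be pebbled at some time, and no pebbles remain at the end.
\item A \emph{black-white} pebbling has the same goal and may also use white pebbles. These may be placed at any time, but may be removed only from ready vertices.
\item In a \emph{reversible} pebbling, both placement and removal require the vertex to be ready. At the end only $t$ carries a pebble.
\end{itemize}
The numbers $\Black$, $\BW$, and $\Rev$ are the minimum, over pebblings of the respective kind, of the largest number of pebbles present at one time.

\paragraph{The query game.}
For $X\subseteq V$, let $A(v,X)$ be the set of vertices $u\neq v$ that have a directed path to $v$ on which no vertex other than $v$ lies in $X$. Let $A[v,X]=A(v,X)\cup\{v\}$. We abbreviate $X\cup\{z\}$ to $X+z$.

The Dymond--Tompa game has two players, Pebbler and Challenger. A \emph{state} is a pair $(v,X)$, and $v$ is called the \emph{current vertex}. The game is over when $A(v,X)=\varnothing$, that is, when $N(v)\subseteq X$. Otherwise Pebbler \emph{queries} a vertex $z\in A(v,X)$. Challenger either \emph{stays}, giving the state $(v,X+z)$, or \emph{jumps}, giving the state $(z,X)$. Let $D(v,X)$ be the least number of queries with which Pebbler can force the game to end, and let $D=D(t,\varnothing)$.

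Each query removes the queried vertex from the set $A(v,X)$, and this set never grows. In particular $D<n$. To \emph{query a set} means to go through its elements and query those that belong to the current set $A(v,X)$ when their turn comes.

The game from $(v,X)$ depends only on the subgraph induced by $A[v,X]$. So $D(v,X)=D(v,X+z)$ when $z\notin A(v,X)$, and therefore
\begin{equation}
D(v,X)\le 1+\max\{D(v,X+z),\,D(z,X)\}\qquad\text{for every } z\in V. \label{eq:any}
\end{equation}
We use one result on pebbling from the literature. Chan~\cite{Cha13} proved that the reversible pebbling number equals the number of pebbles placed in an optimally played Dymond--Tompa game, counting an initial pebble on $t$. In our notation,
\begin{equation}
\Rev=D+1. \label{eq:chan}
\end{equation}

\begin{lemma}[{\bf Monotonicity}]
\label{lem:mono}
Let $(v,X)$ be a state.
\begin{enumerate}
\item[(a)] If $u\in A[v,X]$ and $X'\supseteq X$, then $D(u,X')\le D(v,X)$.
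\item[(b)] If $D(v,X)\ge1$, there is a vertex $z$ such that $D(u,X+z)\le D(v,X)-1$ for all $u\in A[v,X]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $D(v,X)$. If it is zero, then $u=v$ and (a) is clear. Otherwise let $z$ be an optimal query. Every $u\in A[v,X]$ lies in $A[z,X]$ or in $A[v,X+z]$, according to whether its path to $v$ contains $z$. In both cases the induction hypothesis gives $D(u,X'+z)\le D(v,X)-1$, and taking $X'=X$ proves (b). It also gives $D(z,X')\le D(z,X)\le D(v,X)-1$. Applying \eqref{eq:any} to $(u,X')$ proves (a).
\end{proof}

All intervals in this paper are intervals of integers. For a vector $y$ and a set $U$, we write $y(U)=\sum_{u\in U}y_u$, with undefined entries counted as zero.

\section{Overview of the results and techniques}

\subsection{Approximation algorithm for space}

By \eqref{eq:chan}, our task is to approximate $D$. For each integer $k$ we design a test that runs in time polynomial in $n$ and $2^k$. If the test accepts, then $D=\Omega(2^k/\log n)$. If it rejects, we obtain a strategy with $O((k+1)^3\,2^k\log n)$ queries.

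\paragraph{Summarizing a state.}
The set $X$ is too large to be stored in a table. We fix a topological order and record only nested intervals $W_0\subseteq W_1\subseteq\cdots$ that end just before the current vertex. We call them \emph{bands}. The record promises that $W_\ell$ contains $O(2^\ell)$ vertices of $X$. If the bands are aligned with dyadic intervals, then their lengths are described by a monotone sequence of $O(\log n)$ numbers, each of size $O(\log n)$. There are only polynomially many such sequences.

\paragraph{Developing the relaxation.}
For unit jobs and communication delay $\rho$, the delay and phase constraints of~\cite{MRSSV20} can be written as
\[ (S_v-S_u)/\rho+y_{u,v}\ge1 \quad\text{for } u\prec v, \qquad\qquad \sum_{u\prec v}y_{u,v}\le\rho , \]
where $S_v$ is the start time of $v$. Our constraints have the same shape. Suppose that the table already tells us which summaries are good for Challenger later in the game. Each of them must be ruled out in one of two ways: its vertex $u$ is cut off from $v$, or one of its bands $W_\ell$ is crowded. We write this as
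\[ d_u+\sum_\ell y(W_\ell)/2^\ell\ge1 , \]
where $d_u$ is the distance from $u$ to $v$ across a fractional cut. Both the cut and $y$ have budgets. If these constraints are infeasible, then Challenger has a good continuation for every set $X$ that keeps the promise. If they are feasible, rounding gives Pebbler a small set of vertices to query.

\paragraph{Overview of the analysis.}
The test is recursive: a phase of scale $i$ consists of one linear program followed by two phases of scale $i-1$. Losing even a constant factor at each scale would give a polynomial ratio. The danger is that Challenger plays through most of the two inner phases and then jumps out of their band, so that Pebbler has to start again. We avoid this by letting such a jump complete the whole phase.

This rule is affordable on both sides. In the lower bound, the jump crosses the midpoint of a dyadic interval that holds at least $2^i$ vertices of $X$. No midpoint is crossed twice, and each vertex lies in $O(\log n)$ dyadic intervals. In the upper bound, Pebbler pays for the two inner phases only once. Every other restart costs only a cut, and we charge these costs to $y$ by the same dyadic argument. The losses at different scales therefore add up instead of multiplying.

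\subsection{Black and black-white pebbling}

For Theorem~2 we view a black-white pebbling as a schedule with duplication, in which each copy of a job is alive for an interval of time. Pebbler plays on the DAG of copies and searches the time axis. Either a time interval has a small cut, which narrows the search, or many disjoint chains of copies cover it. A chain has at most $n$ copies, however long the schedule is. A short search therefore finds copies that are alive throughout the remaining time, and querying them lowers the memory load.

\section{Approximation Algorithm for Space Minimization}
\label{sec:alg}

Fix an integer $k\ge0$. Section~\ref{sec:pre} defines the summaries, and Section~\ref{sec:lp} defines the test and proves the lower bound. Sections~\ref{sec:round} and~\ref{sec:sched} turn a rejection into a pebbling. Section~\ref{sec:analysis} bounds its cost.

\subsection{Preprocessing the Instance}
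\label{sec:pre}

Number the vertices $0,\dots,n-1$ so that every edge goes from a smaller to a larger vertex. Let $h=\lceil\log_2 n\rceil$. A \emph{block} is an interval $[a2^e,(a+1)2^e)\subseteq[0,2^h)$, where $a$ is an integer and $1\le e\le h$. Every vertex lies in exactly $h$ blocks. We write $\midp(I)$ for the first element of the upper half of a block $I$. For $u<v$, let $I(u,v)$ be the smallest block containing $u$ and $v$. The \emph{anchors} of $v$ are the numbers $2^e\lfloor v/2^e\rfloor$ for $0\le e\le h$. They include $v$ and $0$.

\begin{lemma}[{\bf Anchors and blocks}]
\label{lem:blocks}
Let $u\le v$. Every anchor of $v$ that is at most $u$ is an anchor of $u$. If $u<v$, then the largest such anchor is the left end of $I(u,v)$, and $u<\midp(I(u,v))\le v$.
\end{lemma}
\begin{proof}
We have $2^e\lfloor v/2^e\rfloor\le u$ exactly when $\lfloor u/2^e\rfloor=\lfloor v/2^e\rfloor$. The least such $e$ defines $I(u,v)$. By minimality, $u$ and $v$ lie in different halves of this block.
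\end{proof}

\begin{definition}
A \emph{frame} is a tuple $P=(v;\tau_0,\dots,\tau_{k+1})$, where $v\in V$ and $\tau_0\ge\tau_1\ge\dots\ge\tau_{k+1}=0$ are anchors of $v$. Its \emph{bands} are $W_\ell(P)=[\tau_\ell,v)$, and their \emph{budgets} are
\[ b_0=0,\qquad b_\ell=2^{\ell+1}\quad(1\le\ell\le k+1). \]
A set $X$ \emph{fits $P$ up to $j$} if $|X\cap W_\ell(P)|\le b_\ell$ for all $\ell\le j$. A frame $(u;\tau'_0,\dots,\tau'_{k+1})$ is an \emph{$i$-successor} of $P$ if $u\le v$ and $\tau'_\ell=\tau_\ell$ for all $\ell>i$.
\end{definition}

The $i$-successor relation is transitive, and every $(i-1)$-successor is an $i$-successor. Passing to an $i$-successor can only shrink the bands of index greater than $i$. A vertex has at most $h+1$ anchors, so the number of frames is at most
\begin{equation}
n\binom{h+k+1}{k+1}\le n\,2^{h+k+1}\le 4n^22^k. \label{eq:count}
\end{equation}

\subsection{Linear Programming Relaxation}
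\label{sec:lp}

Let $0\le i\le k$, and let $\cS$ and $\cT$ be sets of frames. Fix a frame $P=(v;\tau_0,\dots,\tau_{k+1})$ and an anchor $\tau\ge\tau_{i+1}$ of $v$. An $i$-successor $P'=(u;\tau'_0,\dots,\tau'_{k+1})$ of $P$ is
\begin{itemize}
\item a \emph{near option} if $P'\in\cS$ and $\tau'_i=\tau$ (so $u\ge\tau$);
\item a \emph{far option} if $P'\in\cT$ and $u<\tau$.
\end{itemize}
The program $\mathrm{LP}_i(P,\tau;\cS,\cT)$ has nonnegative variables $x_u,y_u,d_u$ for $u\in W_{i+1}(P)$, and we set $d_v=0$. Its constraints are
\begin{align}
d_u&\le d_w+x_u &&\text{for each edge $uw$ with } \tau_{i+1}\le u<w\le v, \label{lp:dist}\\
x(W_\ell(P))&\le b_\ell &&\text{for } 0\le\ell\le i+1, \label{lp:x}\\
y(W_{i+1}(P))&\le b_{i+1}+1, \label{lp:y}\\
d_u+\sum_{\ell=0}^{i-1}y(W_\ell(P'))/2^\ell&\ge1 &&\text{for each near option $P'$ with vertex } u, \label{lp:near}\\
d_u+\sum_{\ell=0}^{i}y(W_\ell(P'))/2^\ell&\ge1 &&\text{for each far option $P'$ with vertex } u. \label{lp:far}
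\end{align}
Constraints \eqref{lp:near} and \eqref{lp:far} play the role of delay constraints, and \eqref{lp:x} and \eqref{lp:y} that of phase constraints.

Let $\Move_i(\cS,\cT)$ be the set of frames $P$ for which this program is \emph{infeasible for every} anchor $\tau\ge\tau_{i+1}$ of $v$. Define
\begin{equation}
\Phi_{-1}(\cT)=\cT,\qquad \Phi_i(\cT)=\Move_i\big(\Phi_{i-1}(\Phi_{i-1}(\cT)),\ \cT\big). \label{eq:phi}
\end{equation}
Informally, $\Phi_i(\cT)$ consists of the frames from which Challenger can last through a phase of scale $i$ and finish in $\cT$. Let $\cG$ be the set of frames $P$, with vertex $v$, such that $N(v)$ does not fit $P$ up to $k+1$. Let $P_0=(t;0,\dots,0)$.

\begin{definition}
\emph{Test $k$} accepts if $P_0\in\Phi_k(\cG)$, and rejects otherwise.
\end{definition}

Evaluating $\Phi_k(\cG)$ by \eqref{eq:phi} takes $2^{k+1}-1$ applications of $\Move$. Each of them solves at most $h+1$ linear programs per frame. By \eqref{eq:count}, the test runs in time polynomial in $n$ and $2^k$.

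\begin{lemma}[{\bf Acceptance gives a lower bound}]
\label{lem:lower}
If test $k$ accepts, then $2^k<(h+1)D$.
\end{lemma}

\begin{proof}
Call a triple $(v,X,\delta)$, with $\delta$ an integer, \emph{valid} if $D(v,X)\le\max\{\delta,0\}$. Its potential is
\[ \Psi(v,X,\delta)=(h+1)\delta+\sum_{\text{blocks } I:\ \midp(I)\le v}|X\cap I| . \]
Decreasing $v$ does not increase $\Psi$, and adding a vertex to $X$ increases $\Psi$ by at most $h$. We prove the following claim by induction on $i=0,\dots,k$, for all sets $\cT$.

\medskip\noindent\emph{Claim.} Let $P\in\Phi_i(\cT)$ have vertex $v$, let $(v,X,\delta)$ be valid, and let $X$ fit $P$ up to $i+1$. Then there are an $i$-successor $P'\in\cT$ of $P$, with vertex $v'$, and a valid triple $(v',X',\delta')$, such that $|X'\setminus X|\le2^i$, the set $X'$ fits $P'$ up to $i$, and
\[ \Psi(v',X',\delta')\le\Psi(v,X,\delta)-2^i . \]

We first choose a set $Y$ and an integer $\delta_1$. If $i\ge1$, let $Y=X$ and $\delta_1=\delta$. If $i=0$, let $\delta_1=\delta-1$. In this case let $Y=X$ when $D(v,X)=0$, and otherwise let $Y=X+z$ with $z$ from Lemma~\ref{lem:mono}(b). In all cases, Lemma~\ref{lem:mono} shows that $(u,Y,\delta_1)$ is valid for every $u\in A[v,X]$.

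Let $\tau$ be the smallest anchor of $v$ with $\tau\ge\tau_{i+1}$ and $|Y\cap[\tau,v)|<2^i$. It exists because $v$ qualifies. Let $x$ and $y$ be the indicator vectors of $X$ and $Y$ on $W_{i+1}(P)$. Let $d_u=0$ for $u\in A[v,X]$ and $d_u=1$ otherwise. These values satisfy \eqref{lp:dist}, and they satisfy \eqref{lp:x} and \eqref{lp:y} because $X$ fits $P$ up to $i+1$.

Since $P\in\Phi_i(\cT)$, the program is infeasible. So the constraint of some option $P_1$, with vertex $u$, is violated. It follows that $u\in A[v,X]$ and
\begin{equation}
|Y\cap W_\ell(P_1)|<2^\ell\qquad\text{for } 0\le\ell\le i. \label{eq:light}
\end{equation}
For a near option, the case $\ell=i$ of \eqref{eq:light} holds by the choice of $\tau$, since $W_i(P_1)=[\tau,u)$. In particular, $Y$ fits $P_1$ up to $i$. We distinguish three cases.

\emph{Case 1: $i=0$.} Options of both kinds belong to $\cT$. We take $P'=P_1$ and the triple $(u,Y,\delta_1)$. The potential falls by at least $(h+1)-h=1$.

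\emph{Case 2: $i\ge1$ and $P_1$ is far.} We take $P'=P_1\in\cT$ and the triple $(u,X,\delta)$. By Lemma~\ref{lem:blocks}, the left end $\sigma$ of $I(u,v)$ is an anchor of $v$ with $\tau_{i+1}\le\sigma\le u<\tau$. The minimality of $\tau$ gives $|X\cap I(u,v)|\ge|X\cap[\sigma,v)|\ge2^i$. This block is counted in $\Psi(v,X,\delta)$ but not in $\Psi(u,X,\delta)$, so the potential falls by at least $2^i$.

\emph{Case 3: $i\ge1$ and $P_1$ is near.} Now $P_1\in\Phi_{i-1}(\Phi_{i-1}(\cT))$. We apply the induction hypothesis to $P_1$ and $(u,X,\delta)$. It gives a frame $P_2\in\Phi_{i-1}(\cT)$ and a valid triple whose set $X_2$ fits $P_2$ up to $i-1$. As $W_i(P_2)\subseteq W_i(P_1)$, inequality \eqref{eq:light} gives $|X_2\cap W_i(P_2)|\le2^i+2^{i-1}\le b_i$. So the hypothesis applies a second time, and gives $P'\in\cT$ and a valid triple whose set $X'$ fits $P'$ up to $i-1$. We have $|X'\setminus X|\le2^i$, and hence $|X'\cap W_i(P')|\le2^i+2^i=b_i$. The potential has fallen by at least $2\cdot2^{i-1}$. This proves the claim.

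\medskip
Apply the claim with $i=k$ and $\cT=\cG$ to $P_0$ and $(t,\varnothing,D)$. The resulting set $X'$ has at most $2^k$ elements, so it fits $P'$ up to $k+1$. The set $N(v')$ does not, because $P'\in\cG$. Hence $N(v')\not\subseteq X'$, so $D(v',X')\ge1$ and $\delta'\ge1$. We conclude that $0<\Psi(v',X',\delta')\le(h+1)D-2^k$.
\end{proof}

\subsection{Rounding a Feasible Solution}
\label{sec:round}

Suppose that $P=(v;\tau_0,\dots,\tau_{k+1})$ is not in $\Move_i(\cS,\cT)$. Fix an anchor $\tau$ for which the program is feasible, and a solution $(x,y,d)$. We obtain a cut from $x$, and new frames from $y$. Let $c=8(k+1)$.

\begin{lemma}[{\bf A cut that is small in every band}]
\label{lem:cut}
We can find in polynomial time a set $Z\subseteq W_{i+1}(P)\setminus W_0(P)$ such that
\begin{enumerate}
\item[(a)] $|Z\cap W_{\ell+1}(P)|\le c\,2^\ell$ for $0\le\ell\le i$;
\item[(b)] $d_u<1/2$ for every $u\in A[v,Z]$ with $u\ge\tau_{i+1}$.
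\end{enumerate}
\end{lemma}
\begin{proof}
We use threshold rounding. For $\theta\in[0,1/2)$, let
\[ Z_\theta=\{u\in W_{i+1}(P):\ d_u-x_u\le\theta<d_u\}. \]
This set avoids $W_0(P)$, where $x$ is zero. Suppose that $uw$ is an edge as in \eqref{lp:dist}, that $d_w\le\theta$, and that $u\notin Z_\theta$. Then $d_u-x_u\le\theta$, and so $d_u\le\theta$. A path from $u$ to $v$ stays in $[u,v]$, so induction along the path proves (b) for every $\theta$.

For uniformly random $\theta$ we have $\Pr[u\in Z_\theta]\le2x_u$. By \eqref{lp:x}, some $\theta$ therefore satisfies
\[ \sum_{\ell=0}^{i}\frac{|Z_\theta\cap W_{\ell+1}(P)|}{2^{\ell+2}}\le2(k+1), \]
which implies (a). There are only $O(n)$ different sets $Z_\theta$, and we try all of them.
\end{proof}

For each $u\in[\tau_{i+1},v]$ we define an $i$-successor $P_u=(u;\tau'_0,\dots,\tau'_{k+1})$ of $P$. Set $\tau'_\ell=\tau_\ell$ for $\ell>i$.
\begin{itemize}
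\item If $u\ge\tau$, set $\kappa_u=\tau$ and $\tau'_i=\tau$, and call the indices $\ell<i$ \emph{free}.
\item If $u<\tau$, set $\kappa_u=\tau_{i+1}$, and call the indices $\ell\le i$ \emph{free}.
\end{itemize}
For each free $\ell$, let $\tau'_\ell$ be the smallest anchor $\sigma\ge\kappa_u$ of $u$ with
\begin{equation}
y([\sigma,u))\le\frac{2^\ell}{2(k+1)} . \label{eq:free}
\end{equation}
The anchor $\sigma=u$ always qualifies. All entries are anchors of $u$ by Lemma~\ref{lem:blocks}. They are nonincreasing in $\ell$, because the right side of \eqref{eq:free} grows with $\ell$. So $P_u$ is a frame.

\begin{lemma}[{\bf The new frames are not options}]
\label{lem:frames}
Suppose that $d_u<1/2$. If $u\ge\tau$, then $P_u\notin\cS$. If $u<\tau$, then $P_u\notin\cT$.
\end{lemma}
\begin{proof}
Otherwise $P_u$ would be an option. The sum in its constraint runs over the free indices, so it is at most $1/2$ by \eqref{eq:free}. The constraint would then be violated.
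\end{proof}

\subsection{Computing the Schedule}
\label{sec:sched}

The \emph{stages} of test $k$ are $\cG$ and the $2^{k+1}-1$ sets produced while evaluating $\Phi_k(\cG)$. We treat them as distinct objects, even if some are equal as sets. Each stage other than $\cG$ was computed as $\Move_i(\cS,\cT)$ from two earlier stages, and we store $i$, $\cS$, and $\cT$ with it.

Algorithm~\ref{alg:play} is Pebbler's strategy. All calls act on one shared state of the query game. A call $\Play(\cQ,P)$ is \emph{proper} if $P\notin\cQ$ and the vertex of $P$ is the current vertex. To signal the end of the game we set the current vertex to $-1$, which is smaller than every anchor.

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwData{a stage $\cQ$ and a frame $P=(v;\tau_0,\dots,\tau_{k+1})\notin\cQ$, where $v$ is the current vertex}
\eIf{$\cQ$ is the stage $\cG$}{
  query $N(v)$ in decreasing order, and return as soon as Challenger jumps\;
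  set the current vertex to $-1$\label{line:end}\;
}{
  write $\cQ=\Move_i(\cS,\cT)$, and compute $\tau$, $y$, $Z$ for $P$ as in Section~\ref{sec:round}\;
  query $Z$ in decreasing order, and return as soon as Challenger jumps\label{line:cut}\;
  \While{the current vertex $u$ satisfies $u\ge\tau_{i+1}$}{
    \eIf{$u\ge\tau$}{$\Play(\cS,P_u)$\quad(a \emph{near call})\;}{$\Play(\cT,P_u)$\quad(a \emph{far call})\;}
  }
}
\caption{$\Play(\cQ,P)$}
\label{alg:play}
\end{algorithm}

\begin{lemma}[{\bf Correctness and running time}]
\label{lem:correct}
A proper call makes only proper calls, and it returns with a smaller current vertex. Line~\ref{line:end} is reached only when the game is over. The time between consecutive queries is polynomial in $n$ and $2^k$.
\end{lemma}
\begin{proof}
If $N(v)$ is queried without a jump, then $N(v)\subseteq X$ and the game is over. If $Z$ is queried without a jump, then $A(v,X)$ is disjoint from $Z$, and so $A[v,X]\subseteq A[v,Z]$. All later current vertices other than $-1$ lie in this set. Lemmas~\ref{lem:cut}(b) and~\ref{lem:frames} now show that the calls in the loop are proper. By induction over the stages, each of them lowers the current vertex. Hence the loop ends, and it does so below $\tau_{i+1}\le v$.

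A call cannot return before it has made a query or the game has ended. So between two consecutive queries there is a run of returns followed by a run of nested calls. Both runs have length at most $2^{k+1}$, the number of stages.
\end{proof}

A strategy yields a pebbling by the recursion of Bennett~\cite{Ben89}, as in~\cite{Cha13}. We include the argument in order to bound the delay.

\begin{lemma}[{\bf From a strategy to a pebbling}]
\label{lem:flip}
Suppose that a deterministic strategy ends the game from $(t,\varnothing)$ within $q$ queries, and takes polynomial time per query. Then a reversible pebbling with at most $q+1$ pebbles can be listed with polynomial delay.
\end{lemma}
\begin{proof}
For each node of the strategy's game tree, with state $(v,X)$, we define a procedure $\Flip(v,X)$. It assumes that all of $X$ and none of $A(v,X)$ is pebbled. It makes moves only in $A[v,X]$, and its only net effect is to place or remove the pebble on $v$.

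At a leaf, $v$ is ready and one move suffices. At a node with query $z$, we run $\Flip(z,X)$, then $\Flip(v,X+z)$, and then $\Flip(z,X)$ again. The assumption holds for each of these calls. During each of them, at most one vertex of $A[v,X]$ outside that call's own set is pebbled, namely $v$ or $z$. By induction, a node of height $j$ uses at most $j+1$ pebbles on $A[v,X]$.

The pebbling is $\Flip(t,\varnothing)$. The recursion has depth less than $n$, every leaf outputs a move, and the query at a node is found by replaying the strategy from the root. So the delay is polynomial.
\end{proof}

\subsection{Analysis}
\label{sec:analysis}

We show that a call can be expensive only if it moves Challenger out of a band of large index.

\begin{definition}
A stage $\cQ$ has \emph{overhead} $r=(r_0,\dots,r_{k+1})\ge0$ if the following holds for every proper call $\Play(\cQ,P)$, however Challenger answers. There is an index $\ell$ such that the call makes at most $c\,2^\ell+r_\ell$ queries and returns with current vertex less than the entry $\tau_\ell$ of $P$. We fix one such $\ell$ and call it the \emph{exit level} of the call.
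\end{definition}

\begin{lemma}[{\bf Base stage bound}]
\label{lem:base}
The stage $\cG$ has overhead zero.
\end{lemma}
\begin{proof}
Since $P\notin\cG$, the set $N(v)$ fits $P$ up to $k+1$. In particular it avoids $W_0(P)$. If Challenger jumps to $z$, then $z\in W_{\ell+1}(P)\setminus W_\ell(P)$ for some $\ell\le k$. The queries are made in decreasing order, so there were at most $b_{\ell+1}\le c\,2^\ell$ of them, and $\ell$ is an exit level. If he never jumps, the call returns with current vertex $-1$ after at most $b_{k+1}$ queries, and $k+1$ is an exit level.
\end{proof}

Let $\mathbf{1}_{>i}$ be the vector with ones in the coordinates $\ell>i$ and zeros elsewhere. Define
\[ \lambda=2(k+1)c,\qquad \gamma=3c+5\lambda h,\qquad F_i=(i+1)\gamma\,2^i . \]
Then $F_{-1}=0$, $F_i=2F_{i-1}+\gamma2^i$, and $\gamma\le104(k+1)^2h$.

\begin{lemma}[{\bf Phase bound}]
\label{lem:phase}
Let $\cT$ be a stage to which the test applies $\Phi_i$. Suppose that $\cT$ has overhead $r$, where $r_\ell=0$ for all $\ell\le i$. Then $\Phi_i(\cT)$ has overhead $r+F_i\mathbf{1}_{>i}$.
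\end{lemma}

\noindent\emph{Proof Idea.} The loop may make many calls, but only one of them pays for the two inner phases. Apart from this payment, all but three of the calls can be charged to distinct blocks that carry a proportional amount of $y$.

\begin{proof}
We use induction on $i$, the case $i=-1$ being trivial. Let $i\ge0$ and $\cS=\Phi_{i-1}(\Phi_{i-1}(\cT))$. Two applications of the induction hypothesis show that $\cS$ has overhead $r+2F_{i-1}\mathbf{1}_{>i-1}$. Consider a proper call $\Play(\Phi_i(\cT),P)$.

Suppose that Challenger jumps in line~\ref{line:cut}. He lands in $W_{\ell+1}(P)\setminus W_\ell(P)$ for some $\ell\le i$. By Lemma~\ref{lem:cut}(a) at most $c\,2^\ell$ queries were made, so $\ell$ is an exit level. From now on we assume that he does not jump there. Line~\ref{line:cut} then costs at most $c\,2^i$ queries.

A call in the loop with exit level $\ell$ costs at most $c\,2^\ell+r_\ell$ queries, plus $2F_{i-1}$ if it is a near call and $\ell\ge i$. A near call with $\ell\ge i$ returns below $\tau$, so no near call follows it. Thus the term $2F_{i-1}$ is paid at most once. To bound the remaining terms, we divide the calls into three types. Consider a call on $P_u=(u;\tau'_0,\dots,\tau'_{k+1})$ that has exit level $\ell$ and returns with current vertex $z<\tau'_\ell$.

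\emph{Final calls: $\ell>i$.} Here $z<\tau_\ell\le\tau_{i+1}$, so the loop ends. There is at most one such call, and its term is $c\,2^\ell+r_\ell$.

\emph{Boundary calls: $\ell\le i$ and $z<\kappa_u$.} Such a call is the last near call or the last far call. Since $r_\ell=0$, these calls contribute at most $2c\,2^i$ in total.

\emph{Interior calls: $\ell\le i$ and $z\ge\kappa_u$.} Here $\tau'_\ell>\kappa_u$, so $\ell$ is a free index. By Lemma~\ref{lem:blocks}, the left end $\sigma$ of $I(z,u)$ is an anchor of $u$ with $\kappa_u\le\sigma\le z<\tau'_\ell$. By the minimality of $\tau'_\ell$, this anchor violates \eqref{eq:free}. Therefore
\[ c\,2^\ell+r_\ell=c\,2^\ell\le\lambda\,y([\sigma,u))\le\lambda\,y(I(z,u)). \]
The intervals $(z,u]$ of different calls are disjoint, and each contains the midpoint of its block $I(z,u)$. So these blocks are distinct. Every vertex lies in $h$ blocks, and hence by \eqref{lp:y} the interior calls contribute at most $\lambda h(2^{i+2}+1)\le5\lambda h\,2^i$.

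Apart from the term of a final call, the total number of queries is at most
\[ c\,2^i+2F_{i-1}+2c\,2^i+5\lambda h\,2^i=F_i . \]
If there is a final call, its exit level $\ell>i$ is also an exit level for the outer call. If there is none, then $i+1$ is an exit level, because the loop ends below $\tau_{i+1}$.
\end{proof}

\begin{theorem}[{\bf Space approximation}]
\label{thm:main}
A number $R$ with $\Rev\le R\le O(\log^5 n)\cdot\Rev$ can be computed in deterministic polynomial time. A reversible pebbling with at most $R$ pebbles can be listed with polynomial delay.
\end{theorem}
\begin{proof}
Run tests $0,1,2,\dots$ and let $k$ be the first one that rejects. Either $k=0$ or test $k-1$ accepts, so Lemma~\ref{lem:lower} gives
\[ 2^k\le2(h+1)(D+1)\le2(h+1)n . \]
Thus $k=O(\log n)$ and the running time is polynomial. We output
\[ R=120(k+1)^3h\,2^k+1 . \]
Since test $k$ rejects, the call $\Play(\Phi_k(\cG),P_0)$ is proper. All entries $\tau_\ell$ of $P_0$ are zero. By Lemmas~\ref{lem:base} and~\ref{lem:phase}, the call therefore ends the game within $c\,2^{k+1}+F_k\le R-1$ queries. Lemmas~\ref{lem:correct} and~\ref{lem:flip} provide the pebbling, and so $\Rev\le R$. Finally,
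\begin{equation}
R=O\big((k+1)^3h^2\big)\cdot(D+1)=O(\log^5n)\cdot(D+1), \label{eq:ratio}
\end{equation}
and $D+1=\Rev$ by \eqref{eq:chan}.
\end{proof}

\section{Black and black-white pebbling}
\label{sec:bw}

\begin{theorem}[{\bf Black and black-white pebbling}]
\label{thm:bw}
The number $R$ of Theorem~\ref{thm:main} satisfies $\BW\le\Black\le R\le O(\log^6n)\cdot\BW$.
\end{theorem}

By \eqref{eq:ratio}, it suffices to turn a black-white pebbling into a strategy for Pebbler. The undirected model for this step is the theorem of Hatzel et al.~\cite{HJMPUW24}: a graph with pathwidth less than $a$ and no path on $2^b$ vertices has treedepth at most $10ab$. We can bound only the lengths of directed paths, so we prove the version that we need.

\paragraph{The DAG of copies.}
Fix a black-white pebbling with $s=\BW\le n$ pebbles. We index its configurations by times $0,1,2,\dots$, and regard the graph as empty at all other integer times. Each placement of a pebble on a vertex $v$ creates a \emph{copy} $\alpha$, and we write $\varphi(\alpha)=v$. The \emph{lifetime} of $\alpha$ is the interval of times during which this pebble is present, and we say that $\alpha$ is \emph{alive} at those times. The \emph{execution time} $T(\alpha)$ is the first time of the lifetime for a black pebble, and the last for a white pebble.

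At time $T(\alpha)$, each in-neighbor of $\varphi(\alpha)$ has a live copy. We draw edges from these copies to $\alpha$, and call the resulting graph $H$. The map $\varphi$ sends directed walks of $H$ to directed paths of $G$. Hence $H$ is acyclic, and its directed paths have at most $n$ vertices.

\begin{lemma}[{\bf Playing on copies}]
\label{lem:copies}
For every state $(\beta,X)$ of the query game on $H$, we have $D_G(\varphi(\beta),\varphi(X))\le D_H(\beta,X)$.
\end{lemma}
\begin{proof}
We use induction on the right side. If it is zero, then $N(\varphi(\beta))=\varphi(N(\beta))\subseteq\varphi(X)$. Otherwise we apply \eqref{eq:any} in $G$ to the image of an optimal query in $H$.
\end{proof}

From now on the game is played on $H$. A directed path \emph{covers} an interval of times if the lifetimes of its copies together contain that interval. Consecutive copies on a path have intersecting lifetimes, and all in-neighbors of $\beta$ are alive at time $T(\beta)$. This gives the following fact.
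\begin{itemize}
\item[$(*)$] If $\alpha\in A(\beta,X)$, then some directed path inside $A(\beta,X)$ covers the closed interval between $T(\alpha)$ and $T(\beta)$.
\end{itemize}
The \emph{span} of a state $(\beta,X)$ is the smallest interval containing $T(\alpha)$ for all $\alpha\in A[\beta,X]$. Its \emph{load} is the largest number of copies in $A(\beta,X)$ that are alive at one time of the span. The span can only shrink during play. If the load is zero, the game is over.

\begin{lemma}[{\bf Load reduction}]
\label{lem:load}
From a state with load $s'\ge1$, Pebbler can force one of two outcomes. Either the game ends within $O(s'\log n)$ queries, or, for some $w\ge1$, the load falls to at most $s'-w$ within $O(w\log n)$ queries.
\end{lemma}
\begin{proof}
Let $A_0$ be the set $A(\beta,X)$ of the starting state. Call an interval \emph{$w$-thick} if there are $w$ vertex-disjoint directed paths inside $A_0$ that each cover it, and \emph{$w$-thin} otherwise.

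A $w$-thin interval $[p,q]$ has a \emph{separator}: a set of fewer than $2w$ copies that meets every path inside $A_0$ covering it. To see this, apply Menger's theorem to the paths from the copies alive at $p$ to the copies alive at $q$, and again to the paths in the other direction. Every such path covers $[p,q]$, and every covering path contains such a path.

A \emph{$w$-piece} is an interval that is $w$-thick or consists of a single time. Pebbler plays rounds with $w=1,2,4,\dots$. At the start of round $w$, the span is contained in the union of at most three $w$-pieces. For $w=1$ this follows from $(*)$, by dividing the span at $T(\beta)$.

If $w>s'$, then no $w$-thick interval meets the span. So the span has at most three times. Every remaining copy is alive at its own execution time, and hence there are at most $3s'$ of them. Pebbler queries them all, which ends the game. We now describe a round with $w\le s'$.

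\emph{Events and milestones.} For each thick piece among the three, fix $w$ disjoint paths that cover it. The \emph{events} are the first times of the pieces and the endpoints of the lifetimes of all copies on these paths. There are at most $3+6wn\le9wn$ events.

Set $m_j=j$ for $j\le0$. For $j\ge0$, let $m_{j+1}$ be the least time after $m_j$ such that $[m_j,m_{j+1}]$ is $2w$-thin. Then, for every integer $j$, the interval $[m_j,m_{j+1}]$ is $2w$-thin and $[m_j,m_{j+1})$ is a $2w$-piece. We \emph{mark} $j$ if $[m_{j-2},m_{j+2}]$ contains an event. At most $45wn$ indices are marked.

\emph{Splitting.} To \emph{split at $j$}, Pebbler queries the separators of $[m_{j-1},m_j]$ and $[m_j,m_{j+1}]$, continuing through any jumps. This takes fewer than $8w$ queries. Let $\beta'$ be the current copy afterwards. If $T(\beta')\ge m_j$, then by $(*)$ the span lies strictly after $m_{j-1}$, and we call the outcome \emph{right}. Otherwise, again by $(*)$, the span lies strictly before $m_{j+1}$, and we call the outcome \emph{left}.

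\emph{The search.} Pebbler runs a binary search over the marked indices. He treats $-\infty$ as a marked index with outcome right, and $+\infty$ as one with outcome left. After $O(\log n)$ splits he has consecutive marked indices $j<j'$ with outcomes right and left, respectively. The span now lies in $(m_{j-1},m_{j'+1})$, where $m_{\pm\infty}=\pm\infty$.

If $j'=j+1$, then three $2w$-pieces contain the span, and round $2w$ begins.

Otherwise the intervals $[m_{a-2},m_{a+2}]$ of the unmarked indices $a$ with $j<a<j'$ together contain the span. So the span contains no event. Consider a $w$-piece, among the three, that contains the last time of the span. Its first time is an event, and therefore precedes the span. Thus this piece contains the span and is thick. Each of its $w$ paths has a copy that is alive at some time of the span. The lifetime of this copy has no endpoint in the span, so it contains the whole span. Pebbler queries these $w$ copies. All of them belong to $A_0$, so the load is now at most $s'-w$.

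Round $w$ takes $O(w\log n)$ queries. As $w$ doubles each time, the same bound holds for all rounds up to round $w$ together. The last round has $w\le2s'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bw}]
Start the game on $H$ from $(\beta,\varnothing)$, where $\beta$ is a copy of $t$. The load is at most $s$. Apply Lemma~\ref{lem:load} until the game ends. The values $w$ in the load reductions sum to at most $s$, so $D_H(\beta,\varnothing)=O(s\log n)$. Lemma~\ref{lem:copies} and \eqref{eq:ratio} now give $R=O(s\log^6n)$. The other inequalities hold because $\BW\le\Black\le\Rev\le R$.
\end{proof}

\section{Open Problems}

We have shown that the three classical pebbling numbers can be approximated within polylogarithmic factors in polynomial time. We have not tried to minimize the exponents, and we prove no matching hardness. In \eqref{eq:ratio}, two logarithmic factors come from the dyadic blocks and three from the number of scales. Can the ratio be brought down to $O(\log n)$?

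Our pebbling may use very many moves even when a short pebbling with little space exists. For rematerialization it would be valuable to approximate space and time together. Another direction, closer to the setting of~\cite{MRSSV20}, is to schedule with duplication on several machines that have both limited memory and a communication delay.

\end{document}
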